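# Polynomial Time Posterior Sampling in Sparse Regression with Correlated Covariates by Desparsified Posterior Draws

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the spike-and-slab posterior of a high-dimensional linear regression can be sampled in polynomial time when the covariates are strongly correlated. We prove that an annealed Gibbs sampler is accurate in total variation, on average over data from the model, for arbitrary slabs and noise levels. Suppose that $k$ out of $p$ coefficients are expected to be non-zero and that $p/k$ exceeds a power of $\log p$. For sub-gaussian covariates with any well conditioned covariance matrix, a sample of order $(k+\log p)\log^2p$ suffices. For a fixed design we only need a bound on the spectral norm and well conditioned submatrices of polylogarithmic size. No restricted isometry, incoherence or $\beta_{\min}$-condition is imposed. The proof desparsifies one posterior draw while treating a second draw as the true parameter.

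*Keywords and phrases*: spike-and-slab prior, Gibbs sampler, correlated design, desparsification, weak Poincaré inequality.

*JEL codes*: C11, C15, C55.

## 1 Introduction

Since Mitchell and Beauchamp (1988) and George and McCulloch (1993), the spike-and-slab prior has been the standard Bayesian tool for expressing uncertainty about which covariates matter. Its statistical properties in high dimensions are well understood, see Castillo et al. (2015). Much less is known about computing the posterior, which is a mixture over $2^p$ models. Yang et al. (2016) prove rapid mixing of a Markov chain under conditions on the signal strength that make the posterior concentrate on one model. Montanari and Wu (2024) handle multimodal posteriors, but need a sample size $n$ proportional to $p$.

The nearest results to ours are those of Kumar et al. (2025, 2026). Their first paper gives a polynomial time sampler for a gaussian slab at every noise level when $n$ exceeds $k^3$ up to logarithms, where $k$ is the expected sparsity. It asks whether $n\approx k$ is enough and which other slabs can be handled. The second paper lowers the requirement to $k^{3/2}$. The designs in this line of work are nearly orthogonal on sparse sets, the leading case being independent gaussian entries.

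Near orthogonality excludes the situation in which a posterior over models is most useful, namely when several covariates can explain the same signal. It fails at every sample size for the Toeplitz covariance $\Sigma_{ij}=0.9^{|i-j|}$. The Lasso, in contrast, only needs sparse eigenvalues bounded away from zero and infinity (Bickel et al., 2009). To our knowledge it has been open whether the posterior can be sampled in polynomial time for such designs.

We answer this question affirmatively, up to logarithmic factors in the sparsity. For random designs the covariance matrix can be any matrix with bounded condition number. It need not be known, and neither it nor its inverse has to be sparse. The sample size is nearly linear in $k$ and the slabs are arbitrary. For fixed designs our assumption is weaker than a sparse eigenvalue condition of order $k\,\mathrm{polylog}\,p$, and it can hold even when some $k$ columns are linearly dependent.

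One step of our proof can be written in the form of desparsification as used by Caner and Kock (2018), who build on Zhang and Zhang (2014), van de Geer et al. (2014) and Javanmard and Montanari (2014). They correct a sparse estimator by means of an approximate inverse of the Gram matrix, which splits its error into a gaussian term and a remainder. They also use a sup-norm bound from one estimation step to set up the next. In our analogue, the sparse estimator is a posterior draw and a second draw plays the part of the true parameter. The remainder is then a sum with nearly independent random signs. It is much smaller than the usual $\ell_1$–$\ell_\infty$ bound, which would require $n\gg k^2$. The resulting sup-norm bound can be passed from one noise level to the next.

Several ideas are borrowed. Exchanging clusters between two copies of a system goes back to Swendsen and Wang (1986), van den Berg (1993) and Houdayer (2001). We control the resulting signs with a theorem of Eldan et al. (2022). Exploiting a random support through the spectral norm of the design follows Tropp (2008) and Candès and Plan (2009). The martingale of posteriors along a gaussian channel is as in El Alaoui and Montanari (2022), and the pivot construction in Appendix B is from Ailon et al. (2008). The passage from weak Poincaré inequalities to annealing follows Huang et al. (2024).

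Section 2 describes the model, the sampler and the assumptions. Section 3 desparsifies a posterior draw. Section 4 contains the sampling guarantee, Theorem 3, and Section 5 concludes. The appendix holds the proofs.

## 2 The Model

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix, $\|\cdot\|_\infty$ for the largest absolute entry, and $\circ$ for the entrywise product. The vector $v_T$ agrees with $v$ on $T$ and is zero elsewhere. The submatrix of $M$ with rows $T$ and columns $V$ is $M_{T,V}$, and $M_T=M_{T,T}$. For a measure $\mu$ we put $\mu(f)=\int f\,d\mu$. A non-empty set of vertices in a graph is *connected* if the subgraph it induces is connected.

The letter $C$ denotes universal constants, and $C_\kappa$ denotes sufficiently large constants depending only on $\kappa$. Both may change between statements.

### 2.2 The model

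Let
$$Y=X\beta_0+u,\qquad u\sim N(0,\sigma^2I_n),$$
where $X$ is $n\times p$ with $p\ge2$, and $X,\beta_0,u$ are independent. Put $\hat\Sigma=X'X/n$ and let $S_0$ be the support of $\beta_0$. The prior and $\sigma>0$ are known. The task is to draw from the posterior $\Pi(\cdot\mid X,Y)$ of $\beta_0$.

**Assumption 1.** *The entries $\beta_{0,j}\sim\pi_j$ are independent, and $P(\beta_{0,j}\neq0)\le q:=k/p$ for some $k\ge1$. A pilot estimator $\hat\beta=\hat\beta(X,Y)$ and numbers $B\ge e$ and $\delta\in(0,1)$ are given such that $P(\|\hat\beta-\beta_0\|>B\sigma)\le\delta$.*

The slabs may be discrete, asymmetric or heavy tailed. The second sentence only fixes notation, since one can take $\hat\beta=0$ and $B$ large. With the Lasso as pilot, $B$ can be a constant at every noise level, see Corollary 1.

Let $\kappa\ge1$ be the eigenvalue bound in the assumptions below, and define
$$\ell=C_0\log\big(\kappa np\log(B)/\delta\big),\qquad R=33\kappa^{3/2}\sqrt\ell,\qquad \gamma=10^{-6}/(\kappa^3\ell),$$
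where $C_0$ is a large universal constant. One may think of $\ell$ as $\log p$.

### 2.3 The annealed Gibbs sampler

Put $\sigma_\omega=B\sigma/\delta$, $\rho=(1-1/(32n))^{1/2}$, $N=\lceil64n(\ell+\log(B/\delta))\rceil$ and $\sigma_t=\rho^{t-N}\sigma$ for $t=0,\dots,N$. Then $\sigma_N=\sigma$ and $\sigma_0\ge e^\ell\sigma_\omega$. Let $g,g_1,\dots,g_N$ be independent standard gaussian vectors.

**Algorithm**

1. Set $\omega=\hat\beta+\sigma_\omega g$.
2. Set $Y_N=Y$ and $Y_{t-1}=Y_t+(\sigma_{t-1}^2-\sigma_t^2)^{1/2}g_t$ for $t=N,\dots,1$.
3. Draw an initial state from the product law $\pi^\omega(d\beta)\propto\prod_je^{-(\beta_j-\omega_j)^2/(2\sigma_\omega^2)}\pi_j(d\beta_j)$.
4. For $t=1,\dots,N$, perform $m$ Gibbs updates for
$$\mu_t(d\beta)\propto e^{-\|Y_t-X\beta\|^2/(2\sigma_t^2)}\,\pi^\omega(d\beta).$$
5. Return the final state $\tilde\beta$.

A Gibbs update picks a set $T$ uniformly from a given family and redraws $\beta_T$ from its conditional law under $\mu_t$.

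- The *single-site version* uses the singletons and $m=\lceil3p\ell e^{273\kappa^4\ell}\rceil$.
- The *block version* uses the family $\mathcal T$ defined below and $m=\lceil3\ell|\mathcal T|\rceil$.

A single-site update costs $O(n)$ arithmetic operations and one draw from $\pi_j$ reweighted by a gaussian density. Like Kumar et al. (2025), we count such a one-dimensional draw as one operation. For gaussian slabs, a block update is a draw from an explicit mixture of $2^{|T|}$ gaussians.

### 2.4 Conditions on the design

We treat fixed and random designs.

**Assumption 2 (fixed design).**

- a) *Every principal submatrix of $\hat\Sigma$ with at most $C_\kappa\ell^4$ rows has its eigenvalues in $[1/\kappa,\kappa]$.*
- b) $k\le p/(C_\kappa\ell^3\|\hat\Sigma\|)$.
- c) $k\le p/(C_\kappa\ell^{12})$.

Part b) is the sparsity condition of Candès and Plan (2009), up to logarithms. They also require all correlations to be $O(1/\log p)$, whereas part a) permits correlations close to one if $\kappa$ is large.

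If the eigenvalue bounds in a) hold for all submatrices with at most $K$ rows, then splitting the columns into groups gives $\|\hat\Sigma\|\le\kappa\lceil p/K\rceil$. Given c), parts a) and b) therefore follow from bounded sparse eigenvalues of order $K=C_\kappa(k+\ell)\ell^3$.

The converse is false. Let $X=(\sqrt nI_n,H)$, where $H$ is a Sylvester–Hadamard matrix and $n$ is a large power of four. If $\ell=O(\log n)$, Assumption 2 allows $k$ of order $n/\ell^{12}$, although some $2\sqrt n$ columns are linearly dependent.

**Assumption 3 (random design).** *The rows $X_i$ are i.i.d. with mean zero and covariance matrix $\Sigma$. The eigenvalues of $\Sigma$ lie in $[2/\kappa,\kappa/2]$, and $E\exp((h'X_i)^2/\kappa^2)\le2$ for all unit vectors $h$. Furthermore, $n\ge C_\kappa(k+\ell)\ell^2$ and $k\le p/(C_\kappa\ell^{12})$.*

Both assumptions are used only through the following consequence. It says that on a typical support the strong correlations form small clusters, while the remaining correlations have small spectral norm.

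**Cluster condition.** *There are a graph on $\{1,\dots,p\}$, a number $b\in[1,\ell/3]$ and a symmetric matrix $W$ with $W_{ij}=\hat\Sigma_{ij}$ for all non-adjacent $i\ne j$, such that the following holds. Let $\mathcal T$ and $\mathcal V$ be the families of connected sets of size at most $4b$ and $24b$, respectively.*

- a) *$|\mathcal V|\le e^{25\ell}$, and $\hat\Sigma_V$ has its eigenvalues in $[1/\kappa,\kappa]$ for every $V\in\mathcal V$.*
- b) *Given $X$, the set $S_0$ is regular with probability at least $1-4e^{-\ell}$.*

*Here a set $S$ is called regular if*
$$|S\cap V|\le\tfrac25(|V|+b)\ \text{ for all connected }V,\qquad \|W_{S\cup T}\|\le\gamma\ \text{ for all }T\in\mathcal T.\tag{1}$$

**Lemma 1.** *Let Assumption 1 hold.*

*(i) Assumption 2 implies the cluster condition. One can take $b=3\ell/\log(p/k)$ and join $i\neq j$ when $|\hat\Sigma_{ij}|>\gamma/(C_1\ell)$, for a universal constant $C_1$. Then $|\mathcal T|\le p\min\{(C_\kappa\ell^4)^{4b},e^{4\ell}\}$.*

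*(ii) Under Assumption 3, the cluster condition holds with probability at least $1-Ce^{-\ell}$.*

## 3 Desparsification

In this section and in Theorem 2, Assumption 1 holds and $X$ is fixed and satisfies the cluster condition. We work in the *ideal experiment*, where step 1 is replaced by $\omega=\beta_0+\sigma_\omega g$. The proof of Theorem 3 accounts for this change.

In the ideal experiment, $\mu_t$ is the conditional law of $\beta_0$ given $\mathcal F_t=\sigma(\omega,Y_0,\dots,Y_t)$, for $0\le t\le N$. This has two consequences.

- A draw from $\mu_t$ has the same joint law with $(\omega,Y_0,\dots,Y_t)$ as $\beta_0$ has.
- For every Borel set $A$, the sequence $\mu_t(A)$ is a martingale.

### 3.1 Desparsifying a posterior draw

For a pair $x=(\beta^1,\beta^2)$ with supports $S^1$ and $S^2$, define
$$U=S^1\cup S^2,\qquad v=\frac{\sqrt n(\beta^1-\beta^2)}{\sigma_t},\qquad z^i=\frac{X'(Y_t-X\beta^i)}{\sigma_t\sqrt n}.$$
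If $\beta^i$ is a draw from $\mu_t$, then $S^i$ is distributed as $S_0$ and $z^i\sim N(0,\hat\Sigma)$.

We call the connected components $T_1,\dots,T_r$ of $U$ its *clusters*. We call $U$ *thin* if $|U\cap V|\le\frac45(|V|+b)$ for every connected $V$. The union of any two regular sets is thin, however they depend on each other. Taking $V=T_a$ shows that all clusters of a thin set belong to $\mathcal T$.

For thin $U$, our approximate inverse $\hat\Theta$ is the block diagonal matrix with blocks $\hat\Sigma_{T_a}^{-1}$, padded with zeros outside $U$. We desparsify $\beta^2$ and regard $\beta^1$ as the truth:
$$\beta^2+\hat\Theta X'(Y_t-X\beta^2)/n=\beta^1+\hat\Theta X'(Y_t-X\beta^1)/n+(\hat\Theta\hat\Sigma-I_p)(\beta^1-\beta^2).$$
Let $\tilde W$ be $W_U$ with the diagonal blocks $W_{T_a}$ set to zero, again padded with zeros. No edge joins two different clusters, so $(\hat\Theta\hat\Sigma-I_p)v=\hat\Theta\tilde Wv$. After rescaling, the identity becomes
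$$v=\hat\Theta(z^2-z^1)-\hat\Theta\tilde Wv.\tag{2}$$
Since $\beta^2$ is itself a posterior draw, both scores are exactly gaussian. Only the remainder $\tilde Wv$ needs further work.

### 3.2 Controlling the remainder

Define the norm $\|v\|_*=\max_{T\in\mathcal T}\|v_T\|$, which dominates $\|v\|_\infty$. We use two sets of pairs:
$$\begin{aligned}\mathcal D_t&=\{x:\ U\text{ is thin},\ \|v\|_*^2\,\|W_U\|\le1/5\}&&\text{(decoupled pairs)},\\ \mathcal C_t&=\{x:\ U\text{ is thin},\ \|v\|_*\le R,\ \|W_U\|\le20\gamma\}&&\text{(close pairs)}.\end{aligned}$$
Because $92R^2\gamma<1/5$, close pairs are decoupled with room to spare:
$$U\text{ thin},\quad\|v\|_*\le2R,\quad\|W_U\|\le23\gamma\quad\Longrightarrow\quad x\in\mathcal D_t.\tag{3}$$

Exchanging $\beta^1$ and $\beta^2$ on a cluster changes the sign of $v$ there and leaves the prior weight of the pair unchanged. For a decoupled pair these signs are nearly independent. This makes the remainder in (2) small and gives a converse to (3).

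**Lemma 2.** *Let $x$ consist of two conditionally independent draws from $\mu_t$. Then $P(x\in\mathcal D_t\setminus\mathcal C_t)\le67e^{-\ell}$.*

Two draws are thus either close or not even decoupled. At the noise level $\sigma_0$ they are close. The martingale property then keeps the second alternative from appearing as the noise decreases.

**Theorem 1.** *Let $\zeta_t=1-\mu_t^{\otimes2}(\mathcal C_t)$. Then $E\zeta_t\le e^{-\ell/5}$ for $t=0,\dots,N$.*

## 4 Sampling

Let $E_Tf$ be the conditional mean of $f$ under $\mu_t$ given the coordinates outside $T$. Closeness of two draws yields weak Poincaré inequalities for both versions of the sampler.

**Theorem 2.** *For every $t$ and every measurable $f:\mathbb R^p\to[0,1]$,*
$$\operatorname{Var}_{\mu_t}(f)\le3\sum_{T\in\mathcal T}\mu_t\big((f-E_Tf)^2\big)+\zeta_t,\tag{4}$$
$$\operatorname{Var}_{\mu_t}(f)\le3e^{273\kappa^4\ell}\sum_{j=1}^p\mu_t\big((f-E_{\{j\}}f)^2\big)+\zeta_t.\tag{5}$$

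We now return to the algorithm as stated in Section 2.3. The following is our main result.

**Theorem 3.** *Let Assumption 1 and either Assumption 2 or Assumption 3 hold. The single-site version performs at most $(\kappa np\log(B)/\delta)^{C\kappa^4}$ updates, and*
$$E\,\big\|\mathcal L(\tilde\beta\mid X,Y)-\Pi(\cdot\mid X,Y)\big\|_{TV}\le3\delta,\tag{6}$$
$$P\big(\|\tilde\beta-\beta_0\|_\infty>R\sigma/\sqrt n\big)\le3\delta.\tag{7}$$
*Under Assumption 2, both bounds also hold for the block version with the graph of Lemma 1(i). It performs $N\lceil3\ell|\mathcal T|\rceil$ updates.*

**Remarks.**

1. By Markov's inequality, the distance in (6) is at most $\sqrt{3\delta}$ with probability at least $1-\sqrt{3\delta}$. As in Kumar et al. (2025), this probability refers to data generated from the model. The guarantee is not uniform over $\beta_0$.

2. The single-site version does not use $\Sigma$, the graph or $\hat\Theta$. These enter only in the proof.

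3. For the block version, the degree of the polynomial does not depend on $\kappa$. Suppose $\kappa$ is fixed, $k\le p^{1-\epsilon}$, and $n$, $B$ and $1/\delta$ are polynomial in $p$. Then the blocks have bounded size, and $np\,\mathrm{polylog}\,p$ updates suffice.

4. No lower bound is placed on the non-zero coefficients. The result covers signals at the detection threshold, where the posterior spreads over many models.

The next corollary covers, for example, $\Sigma_{ij}=\varrho^{|i-j|}$ for every fixed $|\varrho|<1$.

**Corollary 1.** *Fix $\kappa\ge2$ and $\epsilon>0$. Let the rows of $X$ be i.i.d. $N(0,\Sigma)$, with the eigenvalues of $\Sigma$ in $[2/\kappa,\kappa/2]$. Let the prior be as in Assumption 1, with $k\le p^{1-\epsilon}$ and $C_\kappa(k+\log p)\log^2p\le n\le p$. For all large $p$, uniformly over the slabs and over $\sigma>0$, one Lasso fit and $p^{C_\kappa}$ single-site updates give a draw whose expected total variation distance from the posterior is at most $3/p$.*

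## 5 Conclusion

We have shown that correlation among the covariates does not prevent polynomial time sampling from a spike-and-slab posterior. Up to logarithmic factors, the eigenvalue conditions used for the Lasso are enough. The main step is to desparsify one posterior draw against another, which turns the remainder into a sum with nearly independent signs. The result needs a correctly specified prior and noise variance. Our constants and powers of $\ell$ are not optimized and are too large for practical use. Misspecified priors and the best logarithmic factors are left for future work.

## Appendix

Appendix A collects auxiliary lemmas and proves Lemmas 1 and 2. Appendix B proves the theorems. We take $C_0$ so large that
$$\max\{\kappa n,\ p,\ N,\ 1/\delta\}\le e^{\ell/100}\tag{A.1}$$
and that $\ell$ exceeds any universal constant required below.

### Appendix A – auxiliary lemmas

The first lemma lists published results.

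**Lemma A.1.**

*(i) (Eldan et al., 2022, Theorem 1.) Let $\varepsilon\in\{\pm1\}^r$ have law proportional to $\exp(\frac12\varepsilon'J\varepsilon+h'\varepsilon)$, with $0\preceq J\prec I$. For every function $\varphi$,*
$$(1-\|J\|)\operatorname{Var}(\varphi)\le\sum_aE\operatorname{Var}(\varphi\mid\varepsilon_{-a}).$$

*(ii) (Tropp, 2008, Theorem 1.1.) Let $H$ be a symmetric $p\times p$ matrix with zero diagonal and columns $H_{\cdot j}$. Let $S$ contain each index independently with probability $q$. For $r\ge\max\{2,2\log p\}$,*
$$(E\|H_S\|^r)^{1/r}\le C\big(r\|H\|_\infty+\sqrt{qr}\max_j\|H_{\cdot j}\|+q\|H\|\big).$$

*(iii) (Borgs et al., 2013, Lemma 2.1.) A graph with $p$ vertices and degrees at most $d$ has at most $p(ed)^{s-1}$ connected sets of size $s$.*

*(iv) (Vershynin, 2018, Theorem 4.6.1.) For rows as in Assumption 3, a fixed index set $I$ and $y>0$ with $|I|+y\le n$,*
$$P\big(\|(\hat\Sigma-\Sigma)_I\|>C_\kappa\sqrt{(|I|+y)/n}\big)\le2e^{-y}.$$

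We also use the Chernoff bound: for independent $Z_i\in[0,a]$,
$$P\Big(\sum_iZ_i>2\sum_iEZ_i+ay\Big)\le e^{-y}.\tag{A.2}$$

**Proof of Lemma 1.** (i) Put $\tau=\gamma/(C_1\ell)$ and $d=\lceil\kappa^2/\tau^2\rceil$. Every vertex has fewer than $d$ neighbours. Otherwise some principal submatrix with $d+1$ rows would have a column of norm greater than $\tau\sqrt d\ge\kappa$, contradicting Assumption 2a).

Let $D=\frac13\log(1/q)$, so that $b=\ell/D$. Assumption 2c) gives $e^D\ge32d$. Together with $q\ge1/p$ this gives $1\le b\le\ell/3$. By Lemma A.1(iii),
$$|\mathcal T|\le p(ed)^{4b}\le pe^{4\ell},\qquad|\mathcal V|\le p(ed)^{24b}\le e^{25\ell}.$$
Part a) of the cluster condition now follows from Assumption 2a).

For a fixed set $V$ we have $Ee^{3D|S_0\cap V|}\le(1+qe^{3D})^{|V|}=2^{|V|}$, and $2\le e^{D/5}$. Hence the first requirement in (1) fails with probability at most
$$\sum_{V\text{ connected}}2^{|V|}e^{-\frac65D(|V|+b)}\le e^{-6\ell/5}\sum_{s\ge1}p(ed)^{s-1}e^{-Ds}\le pe^{-6\ell/5}\le e^{-\ell}.$$

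For the second requirement, let $W$ be $\hat\Sigma$ with the diagonal and the entries on edges set to zero. Write $\phi=\|\hat\Sigma\|$. Then
$$\|W\|_\infty\le\tau,\qquad\|W_{\cdot j}\|^2\le(\hat\Sigma^2)_{jj}\le\kappa\phi,\qquad q\|W\|\le q(\phi+\kappa d)\le q\phi+\tau.$$
Enlarge $S_0$ to a set $S$ that contains each index independently with probability exactly $q$. Apply Lemma A.1(ii) with $r=2\ell$ and Markov's inequality to $W_S$, and apply (A.2) to each row of $W$. Outside an event of probability $(1+p)e^{-2\ell}\le2e^{-\ell}$,
$$\|W_S\|\le C(\ell\tau+\sqrt{\kappa\ell q\phi}+q\phi),\qquad\max_j\|W_{\{j\},S}\|^2\le2q\kappa\phi+2\ell\tau^2.$$
Every $T\in\mathcal T$ has at most $2\ell$ elements, so
$$\|W_{S\cup T}\|\le\|W_S\|+\sqrt{|T|}\max_j\|W_{\{j\},S}\|+|T|\tau\le C(\ell\tau+\sqrt{\kappa\ell q\phi}+q\phi).$$
For $C_1$ large, Assumption 2b) makes the right side at most $\gamma/2$. Thus (1) holds, even with $\gamma/2$ in place of $\gamma$, with probability at least $1-3e^{-\ell}$.

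(ii) The matrix $\Sigma$ satisfies Assumption 2 in place of $\hat\Sigma$. The proof of (i) therefore gives a non-random graph and a matrix $W^0$ for $\Sigma$. Set $W=W^0+\hat\Sigma-\Sigma$.

By Lemma A.1(iv), for each fixed $I$ with $|I|\le2k+10\ell$,
$$P(\|(\hat\Sigma-\Sigma)_I\|>\gamma/2)\le2e^{-27\ell}.$$
A union bound over $\mathcal V$ gives part a) with probability at least $1-2e^{-2\ell}$. Next, $P(|S_0|>2k+2\ell)\le e^{-2\ell}$ by (A.2), and $S_0$ is independent of $X$. Hence
$$P\Big(\max_{T\in\mathcal T}\|(\hat\Sigma-\Sigma)_{S_0\cup T}\|>\gamma/2\Big)\le3e^{-2\ell}.$$
By Markov's inequality, the conditional probability of this event given $X$ is at most $e^{-\ell}$, except with probability $3e^{-\ell}$. Together with the bound for $W^0$ this gives part b). ∎

From here until the proof of Theorem 3 we are in the setting of Section 3.

**Lemma A.2.** *Suppose $Ee^{h'Z}\le e^{a\|h\|^2/2}$ whenever $h$ is supported on a member of $\mathcal V$. Then $P(\max_{V\in\mathcal V}\|Z_V\|>11\sqrt{a\ell})\le e^{-\ell}$.*

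**Proof.** For an independent standard gaussian vector $G$ and $|V|\le8\ell$,
$$Ee^{\|Z_V\|^2/(4a)}=Ee^{G_V'Z/\sqrt{2a}}\le Ee^{\|G_V\|^2/4}=2^{|V|/2}\le e^{3\ell}.$$
Markov's inequality and a union bound give the probability $e^{25\ell+3\ell-121\ell/4}\le e^{-\ell}$. ∎

For a pair $x$ and $s\in\{\pm1\}^U$, let $x^s$ be obtained by exchanging $\beta^1_j$ and $\beta^2_j$ wherever $s_j=-1$. Write $x^s=(\beta(s),\beta(-s))$, and let $S(s)$ be the support of $\beta(s)$. The exchange replaces $v$ by $s\circ v$. It preserves $U$ and $\|v\|_*$, and hence also $\mathcal C_t$ and $\mathcal D_t$.

Let $P_x$ and $E_x$ refer to the law
$$P_x(s)\propto\exp\big(-\tfrac14(s\circ v)'\hat\Sigma(s\circ v)\big).$$
Let $s^{(a)}$ be $s$ with all signs on the cluster $T_a$ reversed. Let $\operatorname{Var}_a$ be the variance under $P_x$ given the unordered pair $\{s,s^{(a)}\}$.

**Lemma A.3.** *For every non-negative measurable $F$,*
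$$\int F(x)\,\mu_t^{\otimes2}(dx)=\int E_xF(x^s)\,\mu_t^{\otimes2}(dx).\tag{A.3}$$
*If $x\in\mathcal D_t$, then for every function $\varphi$ and every $h\in\mathbb R^p$,*
$$E_x(\varphi(s)-\varphi(-s))^2\le5\sum_aE_x\operatorname{Var}_a(\varphi),\tag{A.4}$$
$$E_xe^{h'(s\circ v)}\le\exp\big(\tfrac58\|v\|_*^2\|h\|^2\big),\tag{A.5}$$
$$\|W_U\|\le8E_x\|W_{S(s)}\|+2\max_a\|W_{T_a}\|.\tag{A.6}$$

**Proof.** By the parallelogram law, the density of $\mu_t^{\otimes2}$ with respect to $\lambda=\pi^\omega\otimes\pi^\omega$ is
$$w(x)\propto\exp\big(-\|Y_t-X(\beta^1+\beta^2)/2\|^2/\sigma_t^2-\tfrac14v'\hat\Sigma v\big).$$
Thus $P_x(s)=w(x^s)/Z(x)$, where $Z(x)=\sum_sw(x^s)$ is invariant under exchanges. Restrict to the pairs with a given $U$. There each map $x\mapsto x^s$ is an involution, and it preserves $\lambda$ because $\pi^\omega$ is a product measure. Therefore
$$\sum_s\int\frac{w(x)w(x^s)}{Z(x)}F(x^s)\,d\lambda=\sum_s\int\frac{w(x^s)w(x)}{Z(x)}F(x)\,d\lambda=\int wF\,d\lambda.$$
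Summing over $U$ proves (A.3).

Now let $x\in\mathcal D_t$. The remaining claims are trivial if $U$ is empty. Otherwise, condition on all products $s_is_j$ with $i$ and $j$ in the same cluster. It suffices to prove (A.4)–(A.6) under this conditioning.

Let $\varepsilon_a$ be the sign at the smallest index of $T_a$. Then $s\circ v=\sum_a\varepsilon_a\bar v_{T_a}$ for a fixed vector $\bar v$ with $|\bar v_j|=|v_j|$. The matrices $W$ and $\hat\Sigma$ agree between different clusters, and $\varepsilon_a^2=1$. Hence the law of $\varepsilon$ is proportional to $\exp(\frac12\varepsilon'J\varepsilon)$, where
$$J_{ac}=-\tfrac12\bar v_{T_a}'W\bar v_{T_c},\qquad\|J\|\le\tfrac12\|W_U\|\max_a\|v_{T_a}\|^2\le\tfrac1{10}.$$
Adding $I/10$ to $J$ does not change the law. Lemma A.1(i) now gives
$$\operatorname{Var}(\varphi)\le\tfrac54\sum_aE\operatorname{Var}(\varphi\mid\varepsilon_{-a}),\tag{A.7}$$
both for this law and for all its tilts by $e^{y'\varepsilon}$.

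Since $\varepsilon$ and $-\varepsilon$ have the same law, the left side of (A.4) is at most $4\operatorname{Var}(\varphi)$. This proves (A.4).

Applied to linear functions, (A.7) bounds the covariance matrix of $\varepsilon$ by $\frac54I$ under every tilt. That matrix is the Hessian of $y\mapsto\log Ee^{y'\varepsilon}$, and $E\varepsilon=0$. So $\log Ee^{y'\varepsilon}\le\frac58\|y\|^2$. Taking $y_a=h'\bar v_{T_a}$, for which $\|y\|\le\|v\|_*\|h\|$, proves (A.5).

For (A.6), let $a(j)$ index the cluster of $j\in U$. Then
$$1\{j\in S(s)\}=\alpha_j+\theta_j\varepsilon_{a(j)},\qquad(\alpha_j,\theta_j)\in\{(1,0),(\tfrac12,\tfrac12),(\tfrac12,-\tfrac12)\}.$$
Let $\Gamma=E\varepsilon\varepsilon'$ and $M_{ij}=(\Gamma-I)_{a(i)a(j)}$. Regard $\alpha$ and $\theta$ as diagonal matrices, and regard all matrices as indexed by $U$. Then
$$EW_{S(s)}=\alpha W_U\alpha+\theta\big(W_U-\tilde W+M\circ W_U\big)\theta.\tag{A.8}$$
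We have $\Gamma_{aa}=1$ and $(\Gamma^2)_{aa}\le\frac54$, so the rows of $\Gamma-I$ have norm at most $\frac12$. Therefore $M=\sum_cf_ce_c'$, where $f_c(i)=(\Gamma-I)_{a(i)c}$ and $e_c(j)=1\{a(j)=c\}$ satisfy $\sum_cf_c(i)^2\le\frac14$ and $\sum_ce_c(j)^2=1$. For unit vectors $y$ and $\bar y$, the Cauchy–Schwarz inequality gives
$$y'(M\circ W_U)\bar y=\sum_c(y\circ f_c)'W_U(\bar y\circ e_c)\le\tfrac12\|W_U\|.$$
Also $\|\alpha W_U\alpha\|\ge\frac14\|W_U\|$ and $\|\theta\|\le\frac12$. Thus (A.8) yields
$$\tfrac14\|W_U\|\le E\|W_{S(s)}\|+\tfrac14\max_a\|W_{T_a}\|+\tfrac18\|W_U\|,$$
which is (A.6). ∎

**Proof of Lemma 2.** *Step 1: the bound on $\|v\|_*$.* Let $U$ be thin and $T\in\mathcal T$. Let $V$ be the union of $T$ and all clusters that meet $T$. Then $V$ is connected and $|V|\le4b+\frac45(|V|+b)$, so $V\in\mathcal V$. The set $V\cap U$ is a union of clusters, and each block of $\hat\Theta$ has norm at most $\kappa$. Hence (2) gives
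$$\|v\|_*\le\kappa\max_{V\in\mathcal V}\big(\|z^1_V\|+\|z^2_V\|+\|(\tilde Wv)_V\|\big).\tag{A.9}$$
By Lemma A.2, all $\|z^i_V\|$ are at most $11\sqrt{\kappa\ell}$ outside an event of probability $2e^{-\ell}$.

Consider the event $A=\{x\in\mathcal D_t,\ \|v\|_*>R\}$, which is invariant under exchanges. On $A$,
$$\|v\|_*\|\tilde W\|\le2\|v\|_*\|W_U\|\le\frac2{5\|v\|_*}\le\frac25.$$
The matrix $\tilde W$ depends on $x$ only through $U$. By (A.5), the vector $\tilde W(s\circ v)$ satisfies the hypothesis of Lemma A.2 under $P_x$ with $a=1$. So (A.3) gives
$$P\big(A\cap\{\max_{V\in\mathcal V}\|(\tilde Wv)_V\|>11\sqrt\ell\}\big)\le e^{-\ell}.$$
If $A$ occurred outside these exceptional events, (A.9) would give $\|v\|_*\le R$, a contradiction. Thus $P(A)\le3e^{-\ell}$.

*Step 2: the bound on $\|W_U\|$.* Let $\psi(x)=P_x(S(s)\text{ is not regular})$. By (A.3), $E\psi(x)\le4e^{-\ell}$, so $P(\psi(x)>1/16)\le64e^{-\ell}$.

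Regular sets exist, so $\|W_T\|\le\gamma$ for all $T\in\mathcal T$. If $x\in\mathcal D_t$ and $\psi(x)\le1/16$, then (A.6) gives
$$\|W_U\|\le8\big(\gamma+\tfrac1{16}\|W_U\|\big)+2\gamma,$$
that is, $\|W_U\|\le20\gamma$. Adding the probabilities from the two steps completes the proof. ∎

Call a triple of vectors *intransitive* if exactly two of its three pairs belong to $\mathcal C_t$.

**Lemma A.4.** *Three conditionally independent draws $\beta^1,\beta^2,\beta^3$ from $\mu_t$ are intransitive with probability at most $Cpe^{-\ell}$.*

**Proof.** Put $x=(\beta^1,\beta^2)$ and $f(\beta)=1\{(\beta,\beta^3)\in\mathcal C_t\}$. By exchangeability, the probability in question equals $\frac32P(x\in\mathcal C_t,\ f(\beta^1)\ne f(\beta^2))$.

The function $\varphi(s)=f(\beta(s))$ takes only the values 0 and 1, so
$$E_x\operatorname{Var}_a(\varphi)\le P_x\big(\varphi(s)=0,\ \varphi(s^{(a)})=1\big).$$
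Let $\beta^{1,a}$ be $\beta^1$ with its entries on $T_a$ taken from $\beta^2$. Condition on $\mathcal F_t$ and $\beta^3$, and apply (A.3), then (A.4), then (A.3) again. There are at most $p$ clusters, so
$$P\big(x\in\mathcal C_t,\ f(\beta^1)\ne f(\beta^2)\big)\le5p\,P\big(x\in\mathcal C_t,\ f(\beta^1)=0,\ f(\beta^{1,a})=1\text{ for some }a\big).$$

Suppose the event on the right occurs and that $S^1$ and $S^3$ are regular. We check the three conditions in (3) for the pair $(\beta^1,\beta^3)$.

- The set $S^1\cup S^3$ is thin.
- The triangle inequality through $\beta^{1,a}$ gives $\sqrt n\|\beta^1-\beta^3\|_*/\sigma_t\le2R$.
- The set $I=(S^1\cup S^3)\setminus T_a$ lies in the union of the supports of $\beta^{1,a}$ and $\beta^3$, so $\|W_I\|\le20\gamma$. By (1),
$$\|W_{S^1\cup S^3}\|\le\|W_I\|+\|W_{T_a}\|+\|W_{T_a,S^1}\|+\|W_{T_a,S^3}\|\le23\gamma.$$

Since $f(\beta^1)=0$, we conclude that $(\beta^1,\beta^3)\in\mathcal D_t\setminus\mathcal C_t$. By Lemma 2, the event on the right has probability at most $(67+8)e^{-\ell}$. ∎

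**Lemma A.5.** *For $1\le t\le N$, let $h_t=d\mu_{t-1}/d\mu_t$. Then $E\mu_t(h_t^2)\le2$. Moreover, every jointly measurable random set $A$ of pairs satisfies*
$$E\mu_t^{\otimes2}(A)\le\big(2E\mu_{t-1}^{\otimes2}(A)\big)^{1/2}.$$

**Proof.** We have $h_t=e^\Lambda/\mu_t(e^\Lambda)$, where
$$\Lambda(\beta)=\frac{\|Y_t-X\beta\|^2}{2\sigma_t^2}-\frac{\|Y_{t-1}-X\beta\|^2}{2\sigma_{t-1}^2}.$$
By Jensen's inequality, both $\mu_t(h_t^2)$ and $\mu_t(1/h_t)^2$ are at most
$$\mu_t(e^{2\Lambda})\mu_t(e^{-2\Lambda})\le\mu_t(\cosh4\Lambda).$$
The expectation of the right side is $E\cosh(4\Lambda(\beta_0))$.

At $\beta_0$, the two standardized residual vectors are standard gaussian with cross-covariance $\rho I_n$. Their sum and difference are independent. Hence $\Lambda(\beta_0)$ is distributed as $(1-\rho^2)^{1/2}G_1'G_2$ for independent $G_1,G_2\sim N(0,I_n)$. It follows that
$$E\cosh(4\Lambda(\beta_0))=(1-16(1-\rho^2))^{-n/2}=(1-1/(2n))^{-n/2}\le2.$$
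Finally, the Cauchy–Schwarz inequality and $\mu_{t-1}(h_t^{-2})=\mu_t(1/h_t)$ give $\mu_t^{\otimes2}(A)\le\mu_t(1/h_t)\,\mu_{t-1}^{\otimes2}(A)^{1/2}$. Take expectations and apply the Cauchy–Schwarz inequality once more. ∎

### Appendix B – main results

**Proof of Theorem 1.** Write $a_t=E\mu_t^{\otimes2}(\mathcal C_t)$.

*Step 1: $t=0$.* If $S^1$ and $S^2$ are regular, then $U$ is thin. Taking $T$ to be a singleton in (1) shows that all entries of $W_U$ are at most one in absolute value, so $\|W_U\|\le p$. Since $\beta^i-\omega\sim N(0,\sigma_\omega^2I_p)$,
$$E\|v\|^2\le4np\sigma_\omega^2/\sigma_0^2\le4npe^{-2\ell}.$$
Hence $P(x\notin\mathcal D_0)\le8e^{-\ell}+20np^2e^{-2\ell}$. Lemma 2 and (A.1) give $a_0\ge1-Ce^{-\ell}$.

*Step 2: approximating closeness by a partition.* Fix $t\ge1$ and put $M=\lceil e^{\ell/2}\rceil$. Given $\mathcal F_{t-1}$, draw pivots $\xi_1,\dots,\xi_M$ from $\mu_{t-1}$, independently of each other and of everything else. Let $\Omega_i$ be the set of $\beta$ for which $i$ is the smallest index with $(\beta,\xi_i)\in\mathcal C_{t-1}$. These sets are disjoint. Put $\mathcal E=\bigcup_i\Omega_i\times\Omega_i$.

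Take two further independent draws $\beta^1,\beta^2$ from $\mu_{t-1}$. By Lemma A.4, none of the triples $(\beta^1,\beta^2,\xi_i)$ is intransitive, except with probability $CMpe^{-\ell}$. Suppose none is.

- If the pair lies in $\mathcal E$, both members are close to a common pivot. So the pair lies in $\mathcal C_{t-1}$.
- If the pair lies in $\mathcal C_{t-1}$, each pivot is close to both members or to neither. So the pair lies in $\mathcal E$, unless $\beta^2$ is the only one of $\beta^2,\xi_1,\dots,\xi_M$ that is close to $\beta^1$. By exchangeability this has probability at most $1/(M+1)$.

Using Lemma A.5 for the second bound, we obtain
$$E\mu_{t-1}^{\otimes2}(\mathcal E\triangle\mathcal C_{t-1})\le Cpe^{-\ell/2},\qquad E\mu_t^{\otimes2}(\mathcal E\triangle\mathcal C_{t-1})\le Cpe^{-\ell/4}.\tag{B.1}$$

*Step 3: passing to the next noise level.* Given $\mathcal F_{t-1}$ and the pivots, $\mu_t(\Omega_i)$ has mean $\mu_{t-1}(\Omega_i)$. By Jensen's inequality,
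$$E\mu_t^{\otimes2}(\mathcal E)=E\sum_i\mu_t(\Omega_i)^2\ge E\sum_i\mu_{t-1}(\Omega_i)^2=E\mu_{t-1}^{\otimes2}(\mathcal E).$$
With (B.1), this gives $E\mu_t^{\otimes2}(\mathcal C_{t-1})\ge a_{t-1}-Cpe^{-\ell/4}$.

Going from $t-1$ to $t$ multiplies $v$ by $1/\rho\le2$. So $\mathcal C_{t-1}\subseteq\mathcal D_t$ by (3), and Lemma 2 yields $a_t\ge a_{t-1}-Cpe^{-\ell/4}$. Summing over $t$ and using (A.1),
$$1-a_t\le C(N+1)pe^{-\ell/4}\le e^{-\ell/5}.\qquad∎$$

**Proof of Theorem 2.** Put $\varphi(s)=f(\beta(s))$. By (A.3) and (A.4),
$$2\operatorname{Var}_{\mu_t}(f)=\int(f(\beta^1)-f(\beta^2))^2\,d\mu_t^{\otimes2}\le\zeta_t+5\int_{\mathcal C_t}\sum_aE_x\operatorname{Var}_a(\varphi)\,\mu_t^{\otimes2}(dx).\tag{B.2}$$
Fix $x\in\mathcal C_t$ and a cluster $T=T_a$. The pair $\{s,s^{(a)}\}$ determines the signs $s_{-T}$ outside $T$. Hence
$$E_x\operatorname{Var}_a(\varphi)\le E_x\operatorname{Var}(\varphi\mid s_{-T}).\tag{B.3}$$
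The quantity $(E_Tf)(\beta(s))$ depends only on $s_{-T}$. So the right side of (B.3) is at most $E_x(f-E_Tf)^2(\beta(s))$. The clusters are distinct members of $\mathcal T$. Bounding the sum over clusters by the sum over $\mathcal T$ and applying (A.3) proves (4).

For (5) we use the perturbation argument of Holley and Stroock (1987). Given $s_{-T}$, the law of $s_T$ is $w\,d\nu/\nu(w)$, where $\nu$ is a product probability measure and
$$w=\exp\big(-\tfrac14(s\circ v)_T'\hat\Sigma(s\circ v)_T\big)\in[e^{-\kappa R^2/4},1].$$
The function $\varphi_j(s)=(E_{\{j\}}f)(\beta(s))$ does not depend on $s_j$. The Efron–Stein inequality for $\nu$ therefore gives
$$\inf_c\nu\big((\varphi-c)^2w\big)\le\operatorname{Var}_\nu(\varphi)\le\sum_{j\in T}\nu\big((\varphi-\varphi_j)^2\big)\le e^{\kappa R^2/4}\sum_{j\in T}\nu\big((\varphi-\varphi_j)^2w\big).$$
Divide by $\nu(w)$ and note that $\kappa R^2/4\le273\kappa^4\ell$. The right side of (B.3) is then at most
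$$e^{273\kappa^4\ell}\sum_{j\in T}E_x(f-E_{\{j\}}f)^2(\beta(s)).$$
The clusters are disjoint, so (B.2) and (A.3) prove (5). ∎

**Proof of Theorem 3.** In Steps 1–3, $X$ is fixed and satisfies the cluster condition. Steps 1 and 2 concern the ideal experiment.

*Step 1: one noise level.* The transition operator $K_t$ of one update is an average of orthogonal projections in $L^2(\mu_t)$. Thus $0\preceq K_t^2\preceq K_t\preceq I$. Let $L=3pe^{273\kappa^4\ell}$ for the single-site version and $L=3|\mathcal T|$ for the block version.

For $0\le f\le1$, Theorem 2 states that $\operatorname{Var}_{\mu_t}(f)\le L\langle f,(I-K_t)f\rangle+\zeta_t$. Therefore
$$\operatorname{Var}_{\mu_t}(K_tf)\le\operatorname{Var}_{\mu_t}(f)-\langle f,(I-K_t)f\rangle\le(1-1/L)\operatorname{Var}_{\mu_t}(f)+\zeta_t/L.$$
Since $0\le K_tf\le1$ and $m\ge L\ell$, iteration gives $\operatorname{Var}_{\mu_t}(K_t^mf)\le e^{-\ell}+\zeta_t$.

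By reversibility, $\mu_{t-1}K_t^m$ has density $K_t^mh_t$ with respect to $\mu_t$. Put $H=e^{\ell/20}$ and split $h_t=\min(h_t,H)+(h_t-H)_+$. Apply the variance bound to $f=\min(h_t,H)/H$, and use $(h_t-H)_+\le h_t^2/(4H)$. This gives
$$\|\mu_{t-1}K_t^m-\mu_t\|_{TV}\le\frac H2\sqrt{e^{-\ell}+\zeta_t}+\frac{\mu_t(h_t^2)}{4H}.$$
By Theorem 1 and Lemma A.5, the expectation of the right side is at most $2e^{-\ell/20}$.

*Step 2: all noise levels.* The law of $\beta_0$ given $\omega$ is $\pi^\omega$. So $E\,\mathrm{KL}(\mu_0\|\pi^\omega)$ is the conditional mutual information $I(\beta_0;Y_0\mid\omega)$, which is at most
$$E\,\mathrm{KL}\big(N(X\beta_0,\sigma_0^2I)\,\|\,N(X\omega,\sigma_0^2I)\big)=\frac{n\sigma_\omega^2\operatorname{tr}\hat\Sigma}{2\sigma_0^2}\le\kappa npe^{-2\ell}.$$
Markov kernels do not increase total variation distance. Pinsker's inequality, Step 1 and (A.1) therefore give
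$$E\|\mathcal L(\tilde\beta\mid\mathcal F_N)-\mu_N\|_{TV}\le\sqrt{\kappa np}\,e^{-\ell}+2Ne^{-\ell/20}\le\delta.$$
Given $\mathcal F_N$, the output is independent of $\beta_0$. So the law of $(Y,\beta_0,\tilde\beta)$ is within $\delta$ of the law of $(Y,\beta^1,\beta^2)$, where $\beta^1$ and $\beta^2$ are conditionally independent draws from $\mu_N$.

*Step 3: the actual algorithm.* The actual and ideal experiments differ only in the conditional law of $\omega$ given $(\beta_0,Y)$. This law is $N(\hat\beta,\sigma_\omega^2I)$ in the first and $N(\beta_0,\sigma_\omega^2I)$ in the second. The expected total variation distance between the two is at most
$$E\min\Big\{1,\frac{\|\hat\beta-\beta_0\|}{2\sigma_\omega}\Big\}\le\frac\delta2+\delta_X,\qquad\delta_X:=P(\|\hat\beta-\beta_0\|>B\sigma\mid X).$$
Thus the actual law of $(Y,\beta_0,\tilde\beta)$ is within $3\delta/2+\delta_X$ of the ideal law of $(Y,\beta^1,\beta^2)$.

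The pair $(Y,\beta^2)$ is distributed as $(Y,\beta_0)$. For two joint laws with the same first marginal, the total variation distance equals the expected distance between the conditional laws. So, given $X$, the left side of (6) is at most $3\delta/2+\delta_X$. By Theorem 1 and $\|v\|_\infty\le\|v\|_*$, the left side of (7) is at most $3\delta/2+\delta_X+e^{-\ell/5}$.

*Step 4: conclusion.* Assumption 1 gives $E\delta_X\le\delta$. By Lemma 1, the cluster condition holds always under Assumption 2, and with probability at least $1-Ce^{-\ell}$ under Assumption 3. Since $Ce^{-\ell}+e^{-\ell/5}\le\delta/2$, both (6) and (7) follow. The number of updates is $Nm$, which is at most $e^{274\kappa^4\ell}$ for the single-site version. ∎

**Proof of Corollary 1.** By (A.2), $|S_0|\le2k+2\log p$ except with probability $p^{-2}$. Use the Lasso with penalty level $C_\kappa\sigma\sqrt{\log(p)/n}$. For this gaussian design and $n\ge C_\kappa|S_0|\log p$, it satisfies
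$$\|\hat\beta-\beta_0\|\le C_\kappa\sigma\sqrt{|S_0|\log(p)/n}$$
except with probability $Cp^{-2}$, whatever the size of the coefficients (Wainwright, 2019, Theorems 7.13 and 7.16). So for large $p$, Assumption 1 holds with $B=e$ and $\delta=1/p$. Then $\ell=O(\log p)$, Assumption 3 holds, and Theorem 3 applies. ∎
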